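\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\newcommand{\flt}{\mathrm{Flt}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\spnewtheorem{prob}{Problem}{\bfseries}{}

\begin{document}

\title{The maximum Chv\'atal rank of lattice-free polytopes is $d^{2+o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
The Chv\'atal rank of a polytope without integer points is the number of rounds of Chv\'atal--Gomory cuts needed to make it empty. In 1987, Cook, Coullard and Tur\'an deduced from the Flatness theorem that this number is bounded in terms of the dimension $d$. Their bound is $d^{O(d)}$, whereas the known examples need only linearly many rounds.

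We prove that $O(d^2\log^{15}d)$ rounds always suffice and that $d^{2-o(1)}$ rounds can be necessary. The upper bound is based on a random walk on the normal vectors of cuts.

As a consequence, every polyhedron given by an integer matrix with subdeterminants at most $\Delta$ has Chv\'atal rank at most $d^{5+o(1)}\Delta\log(2\Delta)$. The previous bound was exponential in $d$.
\end{abstract}

\section{Introduction}

We call a convex set in $\R^d$ \emph{lattice-free} if it contains no integer point, not even on its boundary. Such sets are the infeasible instances of integer programming. By the Flatness theorem, every lattice-free convex body has width at most $\flt(d)$ in some nonzero integer direction, where the flatness constant $\flt(d)$ depends only on $d$. This is the basis of Lenstra's algorithm~\cite{Len}. Mayrhofer, Schade \& Weltge~\cite{MSW} showed that $\flt(d)\ge 2d-O(\sqrt d)$. Reis \& Rothvoss~\cite{RR} proved $\flt(d)=O(d\log^3d)$, which was recently improved to $O(d\sqrt{\log d})$ in~\cite{LRR}.

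A second classical application of flatness concerns the convergence of cutting planes. The \emph{Chv\'atal--Gomory closure} of a closed convex set $K\subseteq\R^d$ is
\[
 K':=\bigl\{x\in K:\ \ip cx\le\lfloor h_K(c)\rfloor\text{ for all }c\in\Z^d\bigr\},
\]
where $h_K(c):=\sup_{x\in K}\ip cx$. We write $K^{(0)}:=K$ and $K^{(t+1)}:=(K^{(t)})'$. The \emph{Chv\'atal rank} of $K$ is the smallest $t$ with $K^{(t)}=\conv(K\cap\Z^d)$. It is finite for rational polyhedra~\cite{Chv,Sch}, but unbounded already in the plane. In contrast, Cook, Coullard \& Tur\'an~\cite{CCT} proved that
\[
 r(d):=\max\{\text{Chv\'atal rank of }P:\ P\subseteq\R^d\text{ a lattice-free rational polyhedron}\}
\]
is finite, see also~\cite[Thm.~23.3]{Sch}. General bounds on the Chv\'atal rank are derived from this quantity~\cite{CGST,Sch}.

The argument in~\cite{CCT} removes the lattice hyperplanes of a flat direction one after the other. It loses a factor of about $\flt(d)$ in each dimension and gives
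\[
 r(d)\le d^{O(d)}.
\]
In view of the lower bounds on $\flt(d)$, no progress on the flatness constant can change this order of growth. From below, Chv\'atal, Cook \& Hartmann~\cite{CCH} showed that $r(d)\ge d$. Their example lies in $[0,1]^d$, where it is optimal by a result of Bockmayr, Eisenbrand, Hartmann \& Schulz~\cite{BEHS}. To our knowledge, neither a single-exponential upper bound nor a superlinear lower bound on $r(d)$ was known.

In this work, we show that $r(d)$ grows polynomially and determine the exponent.

\begin{theorem}\label{thmMain}
We have $d^{2-o(1)}\le r(d)\le O(d^2\log^{15}d)$.
\end{theorem}

The upper bound extends to all compact lattice-free convex sets, since each of them lies in a lattice-free rational polytope.

Theorem~\ref{thmMain} also has consequences for polyhedra that do contain integer points. Cook, Gerards, Schrijver \& Tardos~\cite{CGST} bounded the rank of $\{x:Ax\le b\}$ by $2^{O(d^3)}\Delta^{d+1}$, where $\Delta$ is the largest absolute value of a subdeterminant of $A$. Eisenbrand \& Schulz~\cite{ES} proved that polytopes in $[0,1]^d$ have rank $O(d^2\log d)$, which is nearly tight by work of Rothvoss \& Sanit\`a~\cite{RS}. We obtain a polynomial bound in the first setting, and extend the second to general integer variables.

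\begin{theorem}\label{thmGeneral}
Let $P\subseteq\R^d$ be a rational polyhedron and let $\Delta,N$ be positive integers.
\begin{enumerate}[label=(\roman*),leftmargin=3em]
\item If $P=\{x:Ax\le b\}$ for an integer matrix $A$ whose subdeterminants are at most $\Delta$ in absolute value, then $P$ has Chv\'atal rank at most $d^{5+o(1)}\Delta\log(2\Delta)$.
\item If $P\subseteq[0,N]^d$, then $P$ has Chv\'atal rank at most $d^{4+o(1)}N\log(2N)$.
\end{enumerate}
\end{theorem}

The dependence on $\Delta$ and $N$ is optimal up to the logarithm. Indeed, the well-known triangle $\conv\{(0,0),(0,1),(N,\frac12)\}$ has rank at least $N$ and a description with $\Delta=4N$, see~\cite[Ch.~23]{Sch}. Note that our results count rounds of cuts. The total number of cuts or branching steps can be exponential~\cite{DT}. For the rank with respect to the stronger split closure, we refer to~\cite{BN}.

The upper bound in Theorem~\ref{thmMain} is proved in Section~\ref{secUpper}, and Section~\ref{secWalk} explains the ideas behind it. Section~\ref{secLower} contains the lower bound and Section~\ref{secGeneral} the proof of Theorem~\ref{thmGeneral}. Some remaining problems are listed in Section~\ref{secOpen}.

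\section{Emptying a lattice-free polytope in few rounds}\label{secUpper}

An integer matrix is \emph{primitive} if it can be completed to a unimodular matrix by adding rows. We write $\{s\}:=s-\lfloor s\rfloor$. Fix $0<\varepsilon\le1/10$ and put $\kappa:=1+3\varepsilon$. A centered Gaussian vector $g$ in $\R^k$ with positive definite covariance matrix $\Sigma$ is called \emph{fine} if
\[
 \sum_{y\in\Z^k\setminus\{\zero\}}\exp\Bigl(-\frac{\pi^2}{8}\ip y{\Sigma y}\Bigr)\le\varepsilon .
\]
The \emph{discretization} of $g$ on a translate $\Gamma$ of $\Z^k$ is the random vector that takes each value in $\Gamma$ with probability proportional to the density of $g$. It is always taken to be independent of $g$. We will establish the following three claims.

\begin{enumerate}[label=(\Alph*),leftmargin=3em]
\item\label{cA} For every nonempty lattice-free polytope $Q\subseteq\R^p$ with $1\le p\le d$, there are $k\ge1$, a primitive matrix $C\in\Z^{k\times p}$ and a fine Gaussian $g$ in $\R^k$ with
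\[
 \E\max_{y,z\in Q}\ip g{C(y-z)}\le\beta k .
\]
Here $\beta:=c_0\log^7(2d)\sqrt{\log(1/\varepsilon)}\ge1$ and $c_0$ is an absolute constant.
\item\label{cB} If $g$ is fine and $b$ is its discretization on any translate of $\Z^k$, then
\[
 \E f(b+\sqrt n\,g)\le\kappa\,\E f(\sqrt{n+1}\,g)
\]
holds for all $n\ge1$ and all continuous $f\colon\R^k\to\R_{\ge0}$.
\item\label{cC} If $g$ is fine and $b$ is its discretization on $\Z^k$, then $\E\{\ip by\}\ge1/5$ holds for every $y\in\R^k\setminus\Z^k$.
\end{enumerate}

The closure enters the proof only through the following observation.

\begin{lemma}\label{lemMove}
Let $K$ be compact and convex, $x\in K'$ and $e\in\Z^d$. Then some $\tilde x\in K$ satisfies $\ip e{\tilde x}=\lfloor\ip ex\rfloor$.
\end{lemma}
\begin{proof}
Let $\mu:=\min_{y\in K}\ip ey$. The cut with normal $-e$ gives $\ip ex\ge\lceil\mu\rceil$, so $\mu\le\lfloor\ip ex\rfloor\le\ip ex$. Since $x\in K$, the assertion follows by convexity. \qed
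\end{proof}

We begin by deriving the upper bound from the three claims.

\begin{proof}[of the upper bound in Theorem~\ref{thmMain}]
Let $P$ be a lattice-free rational polyhedron and let $L$ be the linear span of its recession cone. Then $P+L$ is lattice-free, because an integer point of $P+L$ can be moved into $P$ by adding an integer recession direction. Up to a unimodular map, $P+L$ is the product of a lattice-free polytope and a linear space. As the closure is monotone, we may therefore assume that $P$ is a polytope.

Suppose that $P^{(T)}\neq\emptyset$ for some $T\ge d$. We choose $\varepsilon:=1/(10T)$, so that $\kappa^T\le2$.

\medskip\noindent\emph{Frames.}
A \emph{frame} is a sequence $(C_1,g_1),\dots,(C_m,g_m)$ with $m\ge0$, where the matrices $C_j\in\Z^{k_j\times d}$ together form a primitive matrix and $g_j$ is a fine Gaussian in $\R^{k_j}$. In particular, $k_1+\dots+k_m\le d$. Let $R_j$ be the real span of the rows of $C_1,\dots,C_j$, with $R_0=\{\zero\}$. For $x\in P$, $\theta\in\R^{k_j}$ and $n\ge1$ we define
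\begin{align*}
 P_j(x)&:=\{z\in P:\ C_iz=C_ix\text{ for all }i<j\},\\
 U_j(x;\theta,n)&:=\E\max_{z\in P_j(x)}\ip{\theta+\sqrt n\,g_j}{C_j(x-z)} .
\end{align*}
The maximum is nonnegative since $x\in P_j(x)$. It is convex in $\theta+\sqrt n\,g_j$, so $U_j$ is nondecreasing in $n$ by Jensen's inequality. If $b$ is a discretization of $g_j$, then \ref{cB} gives
\begin{equation}\label{eqRound}
 \E_b\,U_j(x;\theta+b,n)\le\kappa\,U_j(x;\theta,n+1).
\end{equation}

The difference $U_j(x;\theta,n)-\ip\theta{C_jx}$ is a concave function of $(C_1x,\dots,C_{j-1}x)$. It is also Lipschitz, because the fibers of a polytope depend Lipschitz continuously on their base point in the Hausdorff distance. Hence it has a supergradient at every point. For each $x\in P$ we thus find an affine function $\ell$ with
\[
 \ell\ge U_j(\,\cdot\,;\theta,n)\text{ on }P,\qquad \ell(x)=U_j(x;\theta,n),\qquad\nabla\ell\in C_j^{\mathsf T}\theta+R_{j-1}.
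\]
We call $\ell$ a \emph{tangent} to $U_j(\,\cdot\,;\theta,n)$ at $x$.

\medskip\noindent\emph{States.}
A \emph{state of level} $n\in\{0,\dots,T\}$ consists of a point $x\in P^{(n)}$, a frame, vectors $\theta_j\in\R^{k_j}$ and affine functions $\ell_1,\dots,\ell_m$ such that
\begin{enumerate}[label=(S\arabic*),leftmargin=3em]
\item\label{sOne} $\ell_j\ge U_j(\,\cdot\,;\theta_j,n+1)$ on $P$ and $\nabla\ell_j\in C_j^{\mathsf T}\theta_j+R_{j-1}$ for all $j$,
\item\label{sTwo} the vector $e:=\sum_j\nabla\ell_j$ lies in $\Z^d$, and $\ip ex\in\Z$.
\end{enumerate}
Its \emph{value} is $V:=\sum_j\ell_j(x)$. All summands are nonnegative by \ref{sOne}. Any point of $P^{(T)}$ with the empty frame is a state of level $T$ and value $0$. Given a state of level $n\ge1$, we will construct a state of level $n-1$, whose data are marked by tildes.

\medskip\noindent\emph{Completing a state.}
Let $1\le j\le m+1$. Suppose that $\tilde\theta_i$ and $\tilde\ell_i$ have been chosen for all indices $i\ge j$ of the new frame, that they satisfy \ref{sOne} for level $n-1$, and that $\sum_{i\ge j}\nabla\tilde\ell_i\in\Z^d+R_{j-1}$. We choose the remaining data for $i=j-1,\dots,1$ in this order.

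If $\sum_{l>i}\nabla\tilde\ell_l\in\Z^d+R_i$, then this sum lies in $\Z^d+R_{i-1}+C_i^{\mathsf T}\xi$ for some $\xi\in\R^{k_i}$. Applying~\eqref{eqRound} to the discretization of $g_i$ on $\Z^{k_i}-\xi-\theta_i$, we find $\tilde\theta_i\in\Z^{k_i}-\xi$ with
\[
 U_i(x;\tilde\theta_i,n)\le\kappa\,U_i(x;\theta_i,n+1)\le\kappa\,\ell_i(x).
\]
Let $\tilde\ell_i$ be a tangent to $U_i(\,\cdot\,;\tilde\theta_i,n)$ at $x$. Then $\sum_{l\ge i}\nabla\tilde\ell_l\in\Z^d+R_{i-1}$, and we can continue.

In the end, $\tilde e:=\sum_i\nabla\tilde\ell_i$ is an integer vector. Lemma~\ref{lemMove} provides $\tilde x\in P^{(n-1)}$ with $\ip{\tilde e}{\tilde x}=\lfloor\ip{\tilde e}x\rfloor$. This is a state of level $n-1$, and its value satisfies
\begin{equation}\label{eqComplete}
 \tilde V=\sum_i\tilde\ell_i(x)-\{\ip{\tilde e}x\}
 \le\kappa\sum_{i<j}\ell_i(x)+\sum_{i\ge j}\tilde\ell_i(x)-\{\ip{\tilde e}x\}.
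\end{equation}
We apply this construction in one of two ways.

\medskip\noindent\emph{Case 1: some $C_jx$ is not an integer vector.}
Take the smallest such $j$ and keep the frame. For $i>j$ we keep $\theta_i$ and $\ell_i$, which is allowed since $U_i$ is nondecreasing in $n$. For $b\in\Z^{k_j}$, put $\tilde\theta_j:=\theta_j+b$ and let $\tilde\ell_j$ be a tangent to $U_j(\,\cdot\,;\tilde\theta_j,n)$ at $x$. Then
\[
 \sum_{i\ge j}\nabla\tilde\ell_i\in e+C_j^{\mathsf T}b+R_{j-1}\subseteq\Z^d+R_{j-1},
\]
so we can complete the state.

The vector $\tilde e-e-C_j^{\mathsf T}b$ lies in $\Z^d\cap R_{j-1}$. By primitivity, it is an integer combination of the rows of $C_1,\dots,C_{j-1}$, and so its scalar product with $x$ is an integer. Together with \ref{sTwo}, this shows that $\{\ip{\tilde e}x\}=\{\ip b{C_jx}\}$. Now let $b$ be the discretization of $g_j$ on $\Z^{k_j}$ and take expectations in~\eqref{eqComplete}. By~\eqref{eqRound} and \ref{cC}, some choice of $b$ yields
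\begin{equation}\label{eqDown}
 \tilde V\le\kappa V-\tfrac15 .
\end{equation}

\medskip\noindent\emph{Case 2: all $C_jx$ are integer vectors.}
Let $\bar C\in\Z^{p\times d}$ complete $C_1,\dots,C_m$ to a unimodular matrix. Since $P$ is lattice-free, we have $p\ge1$, and $Q:=\bar C\,P_{m+1}(x)$ is a nonempty lattice-free polytope. Take $C$ and $g$ from \ref{cA} and extend the frame by $(C_{m+1},g_{m+1}):=(C\bar C,g)$.

Put $\tilde\theta_{m+1}:=\zero$ and let $\tilde\ell_{m+1}$ be a tangent to $U_{m+1}(\,\cdot\,;\zero,n)$ at $x$. Its gradient lies in $R_m$, and $\tilde\ell_{m+1}(x)\le\sqrt n\,\beta k_{m+1}$ by \ref{cA}. Completing the state with $j=m+1$ gives
\begin{equation}\label{eqUp}
 \tilde V\le\kappa V+\sqrt T\,\beta k_{m+1}.
\end{equation}

\medskip\noindent\emph{Counting the steps.}
After $T$ steps we reach a state of level $0$. The numbers $k_{m+1}\ge1$ occurring in Case~2 sum to at most $d$, so Case~1 occurs at least $T-d$ times. Since values are nonnegative, \eqref{eqDown} and~\eqref{eqUp} imply
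\[
 0\le\kappa^T\sqrt T\,\beta d-\frac{T-d}{5}.
\]
Thus $T\le d+10\beta d\sqrt T\le11\beta d\sqrt T$, that is,
\[
 T\le121c_0^2\,d^2\log^{14}(2d)\log(10T).
\]
It follows that $T=O(d^2\log^{15}d)$. \qed
\end{proof}

For \ref{cB} and \ref{cC} we use Poisson summation. Put $\|y\|^2:=2\pi^2\ip y{\Sigma y}$, so that the Fourier transform of the density of $g$ is $e^{-\|y\|^2}$. Then $g$ is fine if and only if $\sum_{y\in\Z^k\setminus\{\zero\}}e^{-\|y\|^2/16}\le\varepsilon$.

\begin{lemma}
Claim~\ref{cB} holds.
\end{lemma}
\begin{proof}
Let $\varphi_s$ be the density of $\sqrt s\,g$. For $s\ge1/2$, Poisson summation shows that the sum of $\varphi_s$ over any translate of $\Z^k$ lies in $[1-\varepsilon,1+\varepsilon]$. If $b$ is the discretization on $\Gamma$, then the density of $b+\sqrt n\,g$ at $v$ is
\begin{align*}
 \frac{\sum_{a\in\Gamma}\varphi_1(a)\varphi_n(v-a)}{\sum_{a\in\Gamma}\varphi_1(a)}
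 &=\varphi_{n+1}(v)\,\frac{\sum_{a\in\Gamma}\varphi_{n/(n+1)}\bigl(a-\frac v{n+1}\bigr)}{\sum_{a\in\Gamma}\varphi_1(a)}\\
 &\le\frac{1+\varepsilon}{1-\varepsilon}\,\varphi_{n+1}(v)\le\kappa\,\varphi_{n+1}(v).
\end{align*}
Multiply by $f(v)\ge0$ and integrate. \qed
\end{proof}

\begin{lemma}
Claim~\ref{cC} holds.
\end{lemma}
\begin{proof}
We measure distances by $\|\cdot\|$. Let $\lambda$ be the smallest norm of a nonzero integer vector. Doubling a point at distance less than $\lambda/4$ from $\Z^k$ doubles this distance. Hence some integer multiple $y^*$ of $y$ has distance at least $\lambda/4$ from $\Z^k$.

If $z_0$ is an integer point closest to $y^*$, then $\|z-y^*\|\ge\|z-z_0\|/2$ for all $z\in\Z^k$. By Poisson summation,
\[
 \E\cos(2\pi\ip b{y^*})=\frac{\sum_{z\in\Z^k}e^{-\|z-y^*\|^2}}{\sum_{z\in\Z^k}e^{-\|z\|^2}}
 \le e^{-\lambda^2/16}+\sum_{z\ne\zero}e^{-\|z\|^2/4}\le2\varepsilon .
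\]
Let $q$ be the probability that $\ip by\in\Z$. The cosine equals $1$ on this event, so $2q-1\le2\varepsilon$. Since $b$ is symmetric and $\{s\}+\{-s\}=1$ for $s\notin\Z$, we get $\E\{\ip by\}=(1-q)/2\ge1/5$. \qed
\end{proof}

For the proof of~\ref{cA} we need three known results. Below, $c_1,c_2,c_3$ are absolute constants, $\gamma$ is a standard Gaussian vector, $|\cdot|$ is the Euclidean norm, and $\Pi_W$ is the orthogonal projection onto $W$.

\begin{enumerate}[label=(F\arabic*),leftmargin=3em]
\item\label{fRR} \emph{Subspace flatness}~\cite{RR}. For every lattice-free convex body $K\subseteq\R^p$, there are $k\ge1$ and a primitive $C\in\Z^{k\times p}$ with $\vol(CK)^{1/k}\le c_1\log^3(2p)$.
\item\label{fUr} \emph{Urysohn's inequality and its reverse}, the latter due to Figiel, Tomczak-Jaegermann and Pisier, see~\cite[Ch.~1 and~6]{AGM}. Every origin-symmetric convex body $D\subseteq\R^k$ satisfies $k\vol(D)^{1/k}\le c_2\,\E h_D(\gamma)$. Moreover, there is a linear map $S$ of determinant $1$ with $\E h_{SD}(\gamma)\le c_2k\log(2k)\vol(D)^{1/k}$.
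\item\label{fRM} \emph{Reverse Minkowski theorem}~\cite{RSD}. If all sublattices of a lattice $L$ of rank $j$ have determinant at least $1$, then $\sum_{y\in L\setminus\{\zero\}}e^{-\pi t^2|y|^2}\le1/2$ holds for $t=10(\log j+2)$.
\end{enumerate}

\begin{lemma}
Claim~\ref{cA} holds.
\end{lemma}
\begin{proof}
Enlarge $Q$ to a lattice-free convex body $K$. Among all primitive matrices $C_0\in\Z^{k\times p}$ with $k\ge1$, choose one that minimizes $\nu:=\vol(C_0(K-K))^{1/k}$. The minimum exists since $K-K$ contains a ball. The Rogers--Shephard inequality $\vol(M-M)\le4^k\vol(M)$ for convex bodies $M\subseteq\R^k$ and \ref{fRR} give $\nu\le4c_1\log^3(2d)$.

Apply \ref{fUr} to $C_0(K-K)$ and put $D:=SC_0(K-K)$ and $\Lambda:=S\Z^k$. Then
\[
 \omega:=\E h_D(\gamma)\le c_2k\log(2k)\,\nu .
\]
For a subspace $W$ spanned by vectors of the dual lattice $\Lambda^*$, let $\delta(W):=\det(\Lambda^*\cap W)$, where $\delta(\{\zero\})=\delta(\R^k)=1$. If $j:=\dim W\ge1$, then a basis of $\Lambda^*\cap W$ defines a primitive $j\times p$ matrix that maps $K-K$ to a body of volume $\delta(W)\vol(\Pi_WD)$. By Jensen's inequality, $\E h_D(\Pi_W\gamma)\le\omega$. So the minimality of $\nu$ and \ref{fUr} yield
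\[
 \nu^j\le\delta(W)\vol(\Pi_WD)\le\delta(W)\Bigl(\frac{c_2\omega}j\Bigr)^j.
\]
Using $(k/j)^j\le e^k$, we conclude that every such $W$ satisfies
\[
 \delta(W)\ge\sigma^{-k/2},\qquad\text{where }\sigma:=(c_3\log(2k))^2>1 .
\]

Now fix $W$ that minimizes $\delta(W)\sigma^{-\dim W}$, and let $j:=\dim W$. Comparison with $\R^k$ shows that $\sigma^{-k/2-j}\le\sigma^{-k}$, and hence $j\ge k/2$.

The lattice $L:=\Pi_W\Lambda$ is dual to $\Lambda^*\cap W$. If $L_0\subseteq L$ is a primitive sublattice of rank $i$, then the choice of $W$ gives
\[
 \det L_0=\frac{\delta(W\cap L_0^\perp)}{\delta(W)}\ge\sigma^{-i}.
\]
Thus \ref{fRM} applies to $\sigma L$. With $\rho:=\log_2(1/\varepsilon)\ge1$ we obtain
\[
 \sum_{y\in L\setminus\{\zero\}}e^{-\rho\pi t^2\sigma^2|y|^2}
 \le\Bigl(\sum_{y\in L\setminus\{\zero\}}e^{-\pi t^2\sigma^2|y|^2}\Bigr)^{\rho}\le\varepsilon .
\]

Put $s:=2t\sigma\sqrt\rho$. Fix a basis of $\Lambda^*\cap W$, let $C\in\Z^{j\times p}$ be the corresponding primitive matrix, and let $g$ be the coordinate vector of $s\,\Pi_W\gamma$ in this basis. As $\pi^2s^2/8\ge\rho\pi t^2\sigma^2$, the last inequality says that $g$ is fine. Finally,
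\begin{align*}
 \E\max_{y,z\in K}\ip g{C(y-z)}&=s\,\E h_D(\Pi_W\gamma)\le s\,\omega\\
 &\le 2j\,c_2\,s\log(2k)\,\nu=j\cdot O\bigl(\log^7(2d)\sqrt\rho\bigr),
\end{align*}
as required. \qed
\end{proof}

\section{A random-walk view}\label{secWalk}

The mechanism of the previous section is easiest to see for a lattice-free polytope $P$ inside a Euclidean ball with center $z$ and radius $R$. Consider pairs $(e,x)$ with $e\in\Z^d$, $x\in P^{(n)}$ and $\ip ex\in\Z$, and give them the value
\[
 V:=\ip e{x-z}+\tfrac14|e|^2\ge-R^2 .
\]
There is a unit vector $b\in\Z^d$ with $\ip bx\notin\Z$. The fractional parts of $\ip{e+b}x$ and $\ip{e-b}x$ sum to $1$. So if we replace $e$ by $e\pm b$ with a random sign and apply Lemma~\ref{lemMove}, then the linear term drops by $1/2$ on average, while the quadratic term grows by $1/4$. Starting from $e=\zero$, we see that $P^{(T)}\ne\emptyset$ implies $T\le4R^2$. In other words, rounding gains an amount linear in $T$, whereas the random walk of $e$ costs only an amount of order $\sqrt T$.

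A general lattice-free polytope can be arbitrarily long, and the walk must avoid long directions. We therefore let it move only in the span of a frame. When the current point is integral on the whole frame, its fiber is lattice-free and flatness supplies new directions. The old directions are not given up. For this reason the costs of the extensions are added in~\eqref{eqUp}, whereas the classical recursion multiplies them.

Several of our tools come from other areas. Fineness is a variant of the smoothing parameter of Micciancio \& Regev~\cite{MR}, and \ref{cB} is a form of a convolution lemma of Regev~\cite{Reg}. The completion of a state is a block version of Klein's randomized rounding~\cite{Kle}. Potentials that average over the remaining random steps are common in online learning~\cite{RSS}. The proof of~\ref{cA} follows the way in which~\cite{RR} combines \ref{fUr} and~\ref{fRM}.

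\section{Lattice-free ellipsoids of large rank}\label{secLower}

In this section we work with a full-rank lattice $\Lambda$ in a Euclidean space, and define the closure with $\Lambda^*$ in place of $\Z^d$. Let $B(z,R)$ be the closed ball with center $z$ and radius $R$. We call $\alpha\in[0,2]$ \emph{attainable} if there is some $R_0$ with the following property. In every dimension, for every lattice whose nonzero dual vectors have length at least $1$, for every $z$ and every $R\ge R_0$, we have
\[
 z\in B(z,R)^{(\lfloor R^\alpha\rfloor)}.
\]

\begin{lemma}\label{lemAttain}
Every $\alpha\in[0,2)$ is attainable.
\end{lemma}
\begin{proof}
Clearly $\alpha=0$ is attainable. Let $\alpha$ be attainable and let $0<\eta<1/2$. We show that all exponents below $1+(\frac12-\eta)\alpha$ are attainable. The supremum $\alpha^*$ of the attainable exponents then satisfies $\alpha^*\ge1+\alpha^*/2$, which proves the lemma.

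Let $j_0:=\lceil2/\eta\rceil+1$ and fix $f$ with $2f>\flt(j)$ for all $j\le j_0$. Let $R$ be large in terms of $\alpha$ and $\eta$, and put $t:=\lfloor(R^{1/2-\eta}/2)^\alpha\rfloor$, so that $1\le t\le R$. We claim that
\begin{equation}\label{eqPhase}
 B(z,s)^{(t)}\supseteq B(z,s-2f-2)\qquad\text{for all }s\in[R/2,R].
\end{equation}
Applying this $\lfloor R/(4f+4)\rfloor$ times shows that $z$ survives $\Omega(Rt)$ rounds, as desired. To prove~\eqref{eqPhase}, write $K:=B(z,s)$ and $\rho:=s-2f-1\ge R/4$.

First, consider $c\in\Lambda^*$ with $0<|c|\le t$. Start with $W:=\R c$. As long as some vector of $\Lambda^*\setminus W$ has distance less than $R^{-\eta}$ from $W$, add it to $W$. When $\dim W=j$, we have $\det(\Lambda^*\cap W)\le R^{1-(j-1)\eta}$. By Minkowski's theorem, this determinant is at least $j^{-j/2}$. Hence the process stops with $\dim W<j_0$.

The lattice $\Pi_W\Lambda$ is dual to $\Lambda^*\cap W$, so by the Flatness theorem it meets every ball of radius $f$ in $W$. We can thus choose $y\in z+W$ with $\Pi_Wy\in\Pi_W\Lambda$ at distance at most $f$ from $z+(\rho+f)c/|c|$. This point satisfies
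\begin{equation}\label{eqWitness}
 \ip cy\in\Z,\qquad\ip c{y-z}\ge\rho|c|,\qquad|y-z|\le\rho+2f .
\end{equation}
Let $D$ be the ball with center $y$ and radius $\sqrt\rho$ in the affine space $y+W^\perp$. Since $(\rho+2f)^2+\rho\le s^2$, we have $D\subseteq K$.

The space $y+W^\perp$ contains a translate of $\Lambda\cap W^\perp$ consisting of points of $\Lambda$. The dual of $\Lambda\cap W^\perp$ is $\Pi_{W^\perp}\Lambda^*$. Therefore the closures of $D$ can be computed within this affine space, where all nonzero dual vectors have length at least $R^{-\eta}$. After rescaling, $D$ has radius $\sqrt\rho\,R^{-\eta}\ge R^{1/2-\eta}/2$. As $\alpha$ is attainable, we get $y\in D^{(t)}\subseteq K^{(t)}$. (If $W^\perp=\{\zero\}$, then $y$ is a lattice point and this is trivial.)

We now show by induction that $K^{(i)}\supseteq B(z,\rho-i/t)$ for $i=0,\dots,t$. Suppose that this holds for some $i<t$. If $0<|c|\le t$, then the point $y\in K^{(i)}$ from~\eqref{eqWitness} gives $\lfloor h_{K^{(i)}}(c)\rfloor\ge\ip cz+\rho|c|$. If $|c|>t$, then
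\[
 \lfloor h_{K^{(i)}}(c)\rfloor\ge\ip cz+\Bigl(\rho-\frac it\Bigr)|c|-1\ge\ip cz+\Bigl(\rho-\frac{i+1}t\Bigr)|c| .
\]
In both cases the cut is valid for $B(z,\rho-(i+1)/t)$. This completes the induction, and $i=t$ gives~\eqref{eqPhase}. \qed
\end{proof}

\begin{proof}[of the lower bound in Theorem~\ref{thmMain}]
By the Minkowski--Hlawka theorem~\cite{GL}, there is a lattice $\Lambda\subseteq\R^d$ of determinant $1$ whose nonzero dual vectors have length $\Omega(\sqrt d)$. A ball of volume $1/2$ has radius $\Omega(\sqrt d)$, and some translate of it contains no point of $\Lambda$. Rescale so that the shortest nonzero dual vector has length $1$. The ball then has radius $\Omega(d)$, and by Lemma~\ref{lemAttain} it survives $d^{2-o(1)}$ rounds. Mapping $\Lambda$ to $\Z^d$ turns it into a lattice-free ellipsoid. Any lattice-free rational polytope containing this ellipsoid has at least the same rank. \qed
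\end{proof}

\section{Polyhedra with integer points}\label{secGeneral}

To pass from Theorem~\ref{thmMain} to Theorem~\ref{thmGeneral}, we adapt the scaling technique of Eisenbrand \& Schulz~\cite{ES}. It rests on the following standard lemma, compare~\cite{CCH}.

\begin{lemma}\label{lemGap}
Let $Q\subseteq\R^d$ be a rational polyhedron, $c\in\Z^d$, $\delta\in\Z$ and $G\in\Z_{\ge0}$. If $\ip cx\le\delta$ holds on $Q\cap\Z^d$ and $\ip cx\le\delta+G$ holds on $Q$, then $\ip cx\le\delta$ holds on $Q^{(G(r(d)+1))}$.
\end{lemma}
\begin{proof}
Closures of rational polyhedra are rational polyhedra, and each face $F$ of $Q$ satisfies $F^{(t)}=Q^{(t)}\cap F$, see~\cite[Sec.~23.1]{Sch}. If $G\ge1$, then the face $\{x\in Q:\ip cx=\delta+G\}$ is lattice-free, so it is disjoint from $Q^{(r(d))}$. One more round gives $\ip cx\le\delta+G-1$, and we conclude by induction. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thmGeneral}]
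By Theorem~\ref{thmMain}, we may assume that $P_I:=\conv(P\cap\Z^d)$ is nonempty. Let $c$ be an integer normal vector in a description of $P_I$. We will find integer vectors $c^0=\zero,c^1,\dots,c^J=c$, each bounded above on $P$, of the form
\[
 c^{i+1}=q_ic^i+f^i,\qquad q_i\in\{1,2\}.
\]
We will also find an integer $G$ and, for each $i<J$, a maximizer $z^i$ of $c^i$ over $P\cap\Z^d$ with
\begin{equation}\label{eqScale}
 \ip{f^i}{x-z^i}\le G\qquad\text{for all }x\in P.
\end{equation}
Put $\delta_i:=h_{P_I}(c^i)$. If $\ip{c^i}x\le\delta_i$ holds on $P^{(t)}$, then~\eqref{eqScale} shows that
\[
 \ip{c^{i+1}}x\le\ip{c^{i+1}}{z^i}+G\le\delta_{i+1}+G
\]
holds on $P^{(t)}$. By Lemma~\ref{lemGap}, the inequality $\ip cx\le h_{P_I}(c)$ is therefore valid after $JG(r(d)+1)$ rounds.

For (ii), Cramer's rule allows us to assume that $\|c\|_\infty\le d!\,N^d$. We obtain $c^i$ from $c/2^{J-i}$ by rounding all entries towards zero, where $J=O(d\log(2dN))$. Then $q_i=2$ and $f^i\in\{-1,0,1\}^d$, so $G=dN$ works.

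For (i), we use two results of~\cite{CGST}, see~\cite[Thms.~17.2 and~17.4]{Sch}. The first says that $P_I$ has a description with integer normals satisfying $\|c\|_\infty\le d^{2d}\Delta^d$. The second says that every optimal solution of a linear program over $P$ is within $\ell_\infty$-distance $d\Delta$ of an optimal integer solution.

Let $v$ maximize $c$ over $P$. Write $c=A^{\mathsf T}\lambda$ with $\lambda\ge0$ supported on linearly independent rows that are tight at $v$. Cramer's rule gives $\|\lambda\|_\infty\le\|c\|_1\Delta$. For a suitable $J=O(d\log(2d\Delta))$, we set
\[
 c^i:=A^{\mathsf T}\lfloor\lambda/2^{J-1-i}\rfloor\qquad(0\le i<J),
\]
rounding entrywise, with $q_i=2$ for $i<J-1$ and $q_{J-1}=1$. Each $f^i$ is an integer vector and a combination of at most $d$ rows that are tight at $v$, with coefficients in $[0,1]$. Thus $v$ maximizes both $c^i$ and $f^i$ over $P$.

Extend the system $Ax\le b$ by a new variable $s$ and the equation $s=\ip{f^i}x$. All subdeterminants of the extended matrix are at most $d\Delta$ in absolute value. Applying the second result in dimension $d+1$, we find an integer maximizer $z^i$ of $c^i$ with $\ip{f^i}{v-z^i}\le(d+1)d\Delta$. Hence~\eqref{eqScale} holds with $G=d(d+1)\Delta$.

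In both cases, the assertion follows from $r(d)\le d^{2+o(1)}$. \qed
\end{proof}

\section{Open questions}\label{secOpen}

Theorem~\ref{thmMain} determines the exponent of $r(d)$, but leaves a subpolynomial gap. We made no attempt to optimize the power of the logarithm.

\begin{prob}
Is $r(d)=\Theta(d^2)$?
\end{prob}

Our lower bound uses polytopes that approximate an ellipsoid, and these may have many facets. The widest known lattice-free bodies, on the other hand, include the simplices of~\cite{MSW}.

\begin{prob}
Are there $d$-dimensional lattice-free simplices of Chv\'atal rank $d^{2-o(1)}$?
\end{prob}

Finally, for $N=1$ the bound in Theorem~\ref{thmGeneral}(ii) is weaker than the one in~\cite{ES}, so the exponents in that theorem may well be improvable.

\begin{prob}
Does every rational polytope in $[0,N]^d$ have Chv\'atal rank at most $d^{2+o(1)}N$?
\end{prob}

\end{document}
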